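\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheoremstyle{athm}{}{}{\itshape}{}{\scshape}{}{.5em}{\thmnote{#3}}
\theoremstyle{athm}
\newtheorem*{athm}{}
\numberwithin{equation}{section}

\newcommand{\q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
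\newcommand{\GL}{{\rm GL}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\dlog}{{\rm dlog}}
\newcommand{\arr}{\rightarrow}
\newcommand{\larr}{\longrightarrow}

\begin{document}
\title[Bloch-Wigner theorem in all weights]{Bloch-Wigner theorem in all weights over truncated polynomial rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any field of characteristic zero. We prove an analogue of the Bloch-Wigner theorem, in every weight, for the relative $K$-groups of $F[t]/(t^m)$ and of all graded Artinian complete intersections over $F$. As Goncharov's conjecture predicts, these groups are the cohomology of a Lie coalgebra, which we obtain from the homology of general linear groups. We also show that the rank spectral sequence of a formal power series ring degenerates in every positive order. The main tool is a product on the homology of $\GL_n$ with coefficients in the cone of the trace map.
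\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The Adams operations split the rational $K$-groups of a commutative ring into pieces $K_j^{(n)}$ of weight $n$. The Bloch-Wigner theorem describes two pieces of weight two by generators and relations. Up to torsion it is the exact sequence
\[
0 \arr K_3^{\rm ind}(R) \arr \mathfrak{p}(R) \arr \Lambda^2R^\times \arr K_2(R) \arr 0,
\]
where $\mathfrak{p}(R)$ is the pre-Bloch group. Suslin proved it for infinite fields \cite{suslin1991}. Mirzaii and Mokari proved it for rings with many units, among them rings of dual numbers \cite{mm}.

Goncharov conjectured that this sequence is the weight two part of a single object \cite{gon1995}. There should be a graded Lie coalgebra $\cL=\bigoplus_{n\geq1}\cL_n$ such that the $i$-th cohomology of the complex
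\begin{equation}\tag{$*$}\label{CE}
\cL_n \overset{\delta}{\larr} (\Lambda^2\cL)_n \larr \cdots \larr \Lambda^n\cL_1,
\end{equation}
placed in degrees $1,\dots,n$, is $K_{2n-i}^{(n)}$. Building on work of Galatius, Kupers and Randal-Williams \cite{gkrw}, Kupers, Rudenko and Sierra have constructed a candidate for a field $F$. It is the \emph{Goncharov Lie coalgebra} $\cG(F)$, which is defined by the $E_\infty$-homology of the groups $\GL_n(F)$. They related it to $K$-theory in weight three \cite{krs1}, and identified it with the motivic Lie coalgebra when $F$ is a number field \cite{krs2}. For general fields the conjecture is open.

The conjecture has an infinitesimal counterpart, which concerns the relative $K$-groups of the rings $F[t]/(t^m)$. It goes back to Cathelineau \cite{cat1996} and Goncharov \cite{gon2004}. In weight two it is understood through the work of Cathelineau \cite{cat1988}, \cite{cat2007}, Bloch and Esnault \cite{be}, and \"Unver \cite{unver2009}. In higher weights it has remained an expectation; see the introduction of \cite{unver2026}.

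In this article we prove it in all weights, over every field $F$ of characteristic zero. We first show that $\cG(R)$ is a Lie coalgebra for every local $\q$-algebra $R$. Let $A=F\oplus A_+$ be a graded Artinian $F$-algebra. We define $\cL(A)$ by dividing $\cG(A)$ by the functional equations, in the inductive manner of Goncharov and Cathelineau: in weights $n\geq2$, a formal family with vanishing cobracket is declared to be constant (Section \ref{sec-poly}). The complex (\ref{CE}) of $\cL(A)$ is the direct sum of the complex of $\cG(F)$ and a relative part, which we mark by $+$. Our main result is the following.

\begin{athm}[{\bf Theorem \ref{main}.}]
Let $F$ be a field of characteristic zero and let $A=F\oplus A_+$ be a graded Artinian complete intersection over $F$. Then for all $n\geq 1$ and all $i$,
\[
H^i(\Lambda^\bullet\cL(A))_n^+\simeq K_{2n-i}^{(n)}(A,A_+).
\]
In particular we have the exact sequence
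\[
0 \arr K_{2n-1}^{(n)}(A,A_+) \arr \cL_n(A)^+ \overset{\delta}{\larr} (\Lambda^2\cL(A))_n^+.
\]
\end{athm}

For $A=F[t]/(t^m)$ the cohomology in degree $1\leq i\leq n$ is therefore a sum of $m-1$ copies of $\Omega_F^{i-1}$.

The proof rests on two observations. The first is that the complex $V\otimes_\q V^\ast\arr R$, given by the trace, is multiplicative on the homology of parabolic subgroups (Section \ref{sec-par}). With trivial coefficients the unipotent radical contributes nothing, by the argument of Nesterenko and Suslin \cite{ns}. With these coefficients it contributes exactly the term that a K\"unneth formula requires. As a result the image of the tangent space of $\cG$ in the Hopf algebra of $\cG$ is closed under multiplication. The second observation is that the identity matrix defines a derivation, and this forces the same image to contain generators in all weights $n\geq2$ (Section \ref{sec-gon}). Together they settle the first order over any infinitesimal neighbourhood of a smooth point. Polarization then gives all orders, and a simplicial resolution, as in Goodwillie's work \cite{goodwillie}, gives complete intersections.

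The method has two further consequences. For local $\q$-algebras it raises the rational vanishing line of \cite{gkrw} by one, to the position known there for fields (Theorem \ref{vanishing}). It also proves, for formal power series and in every positive order, Rognes' conjecture that the rank spectral sequence collapses at $E^2$ (Theorem \ref{rognes}). This gives a second family of Bloch-Wigner sequences, which begin with $\cG_n$ itself.

All rings in this paper are commutative $\q$-algebras and all homology is rational. Unless another ring is indicated, tensor products, exterior powers, K\"ahler differentials and Hochschild homology are taken over $\q$. We write $R^e=R\otimes R$, and $C_\ast(G,E)$ is the normalized bar complex of a group $G$ with coefficients in a module or complex $E$. A bimodule is called symmetric if its two actions agree.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
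\section{The algebra of general linear groups}\label{sec-alg}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $R$ be a local $\q$-algebra. It is a ring with many units, and it is additively generated by $R^\times$. For $V=R^n$ set
\begin{gather*}
\bA_n:=C_\ast(\GL_n(R),\q)_{\Sigma_n},\qquad
\bM_n:=C_\ast(\GL_n(R),V\otimes_RV^\ast)_{\Sigma_n},\\
\bI_n:=C_\ast(\GL_n(R),V\otimes V^\ast)_{\Sigma_n}.
\end{gather*}
Here $\Sigma_n$ acts through conjugation by permutation matrices, so taking coinvariants does not change the homology. We call $n$ the \emph{rank} or the \emph{weight}. Block sum and the shuffle product make $\bA=\bigoplus_{n\geq0}\bA_n$ a commutative differential graded algebra. It is a model for the $E_\infty$-algebra studied in \cite{gkrw}. We have $H_0(\bA)=\q[\sigma]$, where $\sigma\in\bA_1$ is the empty chain.

Extension of matrices by zero makes $\bM=\bigoplus\bM_n$ and $\bI=\bigoplus\bI_n$ into $\bA$-modules. We let $R$ act on $V\otimes V^\ast$ from the left through $V$ and from the right through $V^\ast$. Then $\bI$ is a complex of projective $R^e$-modules and $\bM=R\otimes_{R^e}\bI$. The trace gives $\bA$-linear maps $\bI\arr\bM\arr R\otimes\bA$.

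For an $\bA$-module $N$ let $B(N)=N\otimes_\bA^L\q$ be the bar complex. It is spanned by the words $x[a_1|\dots|a_k]$ with $x\in N$ and $a_i\in\bA$ of positive rank. Put
\[
\cT=\cT(R):=H_\ast(B(\q))={\rm Tor}^\bA(\q,\q).
\]
Shuffles and deconcatenation make $\cT$ a connected graded commutative Hopf algebra, and $H_\ast(B(N))$ a right $\cT$-comodule. In particular $\cT$ is a free graded commutative algebra. Its space of indecomposables $Q\cT$ is the homology of the Harrison complex, that is, of $B(\q)$ in positive rank modulo shuffle products. The part of $Q\cT$ of rank $n$ and degree $d+1$ is the $E_\infty$-homology group
\[
X_{n,d}(R):=H_{n,d}^{E_\infty}(\bA).
\]
We say that a class of rank $n$ and degree $d$ has \emph{excess} $d-2n$. Thus $s:=[\sigma]\in\cT$ has excess $-1$. We will use the following theorem of Galatius, Kupers and Randal-Williams, who proved it for all connected semi-local rings with infinite residue fields \cite{gkrw}.

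\begin{thm}\label{gkrw}
We have $X_{n,d}(R)=0$ for $d<2n-2$. Equivalently, $Q\cT$ vanishes in excess less than $-1$.
\end{thm}

Next let $A=\bigoplus_{\alpha\in\N^k}A_\alpha$ be a graded ring, with $A_0$ local and only finitely many $A_\alpha\neq0$. It has $k$ commuting automorphisms, the $i$-th of which multiplies $A_\alpha$ by $2^{\alpha_i}$. If they act on a vector space $H$, we write $H_\alpha$ for the generalized eigenspace with eigenvalues $2^{\alpha_i}$ and call it the part of \emph{order} $\alpha$.

Filter $\GL_n(A)$ by the congruence subgroups defined by the total degree. The Lyndon-Hochschild-Serre spectral sequences show that $H_d(\GL_n(A))$ has a finite natural filtration whose quotients are subquotients of
\begin{equation}\label{lhs}
H_\ast\Big(\GL_n(A_0),\ \Lambda^\bullet\big(\textstyle\bigoplus_{\alpha\neq0}M_n(A_\alpha)\big)\Big).
\end{equation}
Hence $H_d(\GL_n(A))$ is the direct sum of its parts of order $\alpha\in\N^k$. The same holds with graded coefficients. Comparison of the spectral sequences gives moreover:

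\medskip
\noindent(O) \emph{A graded ring homomorphism which is bijective in all degrees $\beta\leq\alpha$ induces isomorphisms in order $\alpha$.}
\medskip

In a fixed rank, the bar and Harrison complexes have finite filtrations whose quotients are natural summands of tensor powers of $\bA$. So these statements pass to $\cT$ and $Q\cT$.

Now fix a field $F$ of characteristic zero. By a \emph{graded $F$-algebra} we mean a finitely generated algebra $A=F\oplus A_1\oplus A_2\oplus\cdots$. If $A$ is not Artinian, we define the part of order $w$ of any of our invariants by applying it to $A/A_{>N}$ with $N\geq w$. By (O) this does not depend on $N$. For a polynomial ring, this amounts to working with formal power series one order at a time.

A functor on finite dimensional $\q$-vector spaces is \emph{homogeneous of degree $w$} if it has the form $U\mapsto(L\otimes U^{\otimes w})_{\Sigma_w}$. In characteristic zero such functors are closed under subquotients and extensions, and $L$ is the part of order $(1,\dots,1)$ of the value on $\q^w$. Thus (\ref{lhs}) and (O) give the following.

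\begin{lem}\label{polar}
The functor $U\mapsto X_{n,d}(F\otimes\Sym\, U)_w$ is homogeneous of degree $w$. The corresponding space $L$ is the part of order $(1,\dots,1)$ of
\[
X_{n,d}\big(F[\epsilon_1,\dots,\epsilon_w]/(\epsilon_1^2,\dots,\epsilon_w^2)\big).
\]
A sequence of homogeneous functors of degree $w$ is exact if and only if the sequence of their spaces $L$ is exact. \qed
\end{lem}

Finally we describe the first order. For an $\bA$-module $N$, let $B'(N)$ be the part of the bar complex of the square zero extension $\bA\oplus N$ which is spanned by the words with exactly one letter in $N$. The words beginning with that letter form the subcomplex $B(N)[1]$. The shuffle product gives an isomorphism of complexes
\begin{equation}\label{shuffle}
B(\q)\otimes B(N)[1]\overset{\simeq}{\larr}B'(N),
\end{equation}
because it is triangular with respect to the number of letters that precede the letter from $N$.

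\begin{lem}\label{dual}
Grade the ring of dual numbers $R[\epsilon]$ by the powers of $\epsilon$. There is a map of differential graded algebras $\bA(R[\epsilon])\arr\bA\oplus\bM[1]$ which is an isomorphism on homology in orders $0$ and $1$. It induces an isomorphism
\[
X_{n,d}(R[\epsilon])_1\simeq H_{d-1}(B(\bM))_n,
\]
under which the cobracket corresponds to the reduced coaction of $\cT$ followed by the projection to $Q\cT$.
\end{lem}
\begin{proof}
We have $\GL_n(R[\epsilon])=M_n(R)\rtimes\GL_n(R)$. Let $c$ be the tautological $1$-cocycle with values in $M_n(R)$. The first component of our map is reduction modulo $\epsilon$. The second is the cap product
\[
[g_1|\dots|g_k]\mapsto c(g_1)\otimes[\bar g_2|\dots|\bar g_k].
\]
This is a derivation, since the first letter of a shuffle of two words is the first letter of one of them. By the Lyndon-Hochschild-Serre spectral sequence the map is an isomorphism on homology in orders $0$ and $1$. So the part of order $1$ of $\cT(R[\epsilon])$ is the homology of $B'(\bM[1])$. The remaining claims follow from (\ref{shuffle}) and the formula for deconcatenation.
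\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Parabolic subgroups and the trace}\label{sec-par}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For a free $R$-module $V$ of finite rank, consider the complex of $R$-bimodules
\[
C(V):=\big[V\otimes V^\ast\overset{\tr}{\larr}R\big],
\]
placed in degrees $1$ and $0$. Let
\[
\bC:=\bigoplus_{n\geq0}C_\ast(\GL_n(R),C(R^n))_{\Sigma_n}.
\]
This $\bA$-module is the cone of $\bI\arr R\otimes\bA$, and $\bC_0=R$. Its terms are projective as left and as right $R$-modules. The next proposition is the key to the paper.

\begin{prp}\label{pairing}
There are maps of $\bA\otimes\bA$-modules in complexes of $R$-bimodules
\[
\bC\otimes_R\bC\overset{f}{\larr}\bP'\overset{g}{\longleftarrow}\bP\overset{h}{\larr}\bC
\]
such that $f$ and $g$ are quasi-isomorphisms. Here $\bA\otimes\bA$ acts on the last term through multiplication. The first three terms are graded by pairs of ranks $(a,b)$, the maps $f$ and $g$ preserve this grading, and $h$ takes ranks $(a,b)$ to rank $a+b$. For $a=0$ all three maps are the identity of $\bC_b$.
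\end{prp}
\begin{proof}
Let $V=V_1\oplus V_2$ with $V_1=R^a$ and $V_2=R^b$. Put
\[
G=\GL(V_1)\times\GL(V_2),\qquad N={\rm Hom}_R(V_1,V_2)=V_1^\ast\otimes_RV_2,
\]
so that $\Pi=N\rtimes G$ is the stabilizer of $V_2$. The element $z={\rm diag}(I_a,2I_b)$ is central in $G$, and it acts on $H_q(N)=\Lambda^qN$ by $2^q$. Recall that $H_\ast(\Pi,E)=0$ whenever $z-1$ is invertible on $H_\ast(N,E)$.

Write $I_{ij}=V_i\otimes V_j^\ast$. Then $I_{21}$ is a $\Pi$-submodule of $V\otimes V^\ast$ and the trace vanishes on it. Since $z$ acts on it by $2$, we have $H_\ast(\Pi,I_{21})=0$. Let
\[
\bar I=(V\otimes V^\ast)/I_{21}=I_{11}\oplus I_{22}\oplus I_{12}.
\]
The group $N$ acts trivially on $I_{11}\oplus I_{22}\subseteq\bar I$. We identify the bimodules $N\otimes I_{12}$ and $I_{11}\otimes_RI_{22}$ by
\[
(\phi_1\otimes_Rv_2)\otimes(v_1\otimes\phi_2)\longmapsto(v_1\otimes\phi_1)\otimes_R(v_2\otimes\phi_2).
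\]
The complex $C(V_1)\otimes_RC(V_2)$ then becomes
\[
N\otimes I_{12}\overset{d}{\larr}I_{11}\oplus I_{22}\overset{\tr}{\larr}R,
\qquad d(x\otimes_Ry)=\tr(x)\,y-x\,\tr(y).
\]
Take $\nu=\phi_1\otimes_Rv_2\in N$ and $e=v_1\otimes\phi_2\in I_{12}$. In $\bar I$ we have
\begin{align*}
\nu\cdot e&=(v_1+\phi_1(v_1)v_2)\otimes(\phi_2-\phi_2(v_2)\phi_1)\\
&=e+\phi_1(v_1)v_2\otimes\phi_2-v_1\otimes\phi_2(v_2)\phi_1=e+d(\nu\otimes e).
\end{align*}
By additivity this holds for all $\nu$ and $e$.

Let $E=I_{12}\oplus(N\otimes I_{12})$. We make it a $\Pi$-module by letting $G$ act in the evident way and putting $\nu\cdot(e,x)=(e,x+\nu\otimes e)$. By the computation above, the map $E\arr\bar I$, $(e,x)\mapsto e+dx$, is $\Pi$-equivariant. We obtain a complex of $\Pi$-modules
\[
C':=\big[E\larr\bar I\overset{\tr}{\larr}R\big]
\]
together with maps $C(V_1)\otimes_RC(V_2)\arr C'\leftarrow C(V)$.

The first map is injective, and its cokernel $[I_{12}\overset{=}{\arr}I_{12}]$ is acyclic. Both $N$ and $z$ act trivially on its source. Hence
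\[
C_\ast(G,C(V_1)\otimes_RC(V_2))\larr C_\ast(\Pi,C')
\]
is a quasi-isomorphism.

The second map has kernel $I_{21}$ and cokernel $E$. The groups $H_\ast(N,E)$ sit in a long exact sequence with the groups $\Lambda^qN\otimes(N\otimes I_{12})$ and $\Lambda^qN\otimes I_{12}$, on which $z$ acts by $2^q$ and $2^{q-1}$, respectively. So the eigenvalue $1$ occurs only in the source and the target of the connecting map
\[
H_1(N,I_{12})=N\otimes I_{12}\larr H_0(N,N\otimes I_{12})=N\otimes I_{12}.
\]
By the definition of $E$ this map is the identity, up to sign. Therefore $H_\ast(\Pi,E)=0$, and $C_\ast(\Pi,C(V))\arr C_\ast(\Pi,C')$ is a quasi-isomorphism.

Now put
\[
\bP=\bigoplus_{a,b}C_\ast(\Pi,C(V))_{\Sigma_a\times\Sigma_b},\qquad
\bP'=\bigoplus_{a,b}C_\ast(\Pi,C')_{\Sigma_a\times\Sigma_b}.
\]
The map $f$ is the shuffle map followed by the first quasi-isomorphism, $g$ is the second quasi-isomorphism, and $h$ is induced by $\Pi\subseteq\GL(V)$. If $V_1,V_2$ are replaced by $V_1\oplus U_1$, $V_2\oplus U_2$, then $\Pi\times\GL(U_1)\times\GL(U_2)$ embeds in the new parabolic subgroup. Extension by zero is equivariant for this embedding and commutes with all the maps of coefficients above. So the shuffle product makes $\bP$ and $\bP'$ into $\bA\otimes\bA$-modules, and $f,g,h$ are linear. For $h$ this uses the coinvariants under $\Sigma_{a+b}$. The claim about $a=0$ is clear.
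\end{proof}

Define
\[
O=O(R):=H_\ast(B(\bC)).
\]
In rank zero this is $R$. Since $B(\bA)$ is acyclic in positive rank, the part of $O$ of rank $n\geq1$ and degree $d$ is
\begin{equation}\label{OI}
O_{n,d}\simeq H_{d-1}(B(\bI))_n.
\end{equation}
The projection $\bC\arr\bC_0=R$ induces a map of $\cT$-comodules
\[
\rho:O\larr R\otimes\cT.
\]
We denote its image by $\cR$. The contraction $a[a_1|\dots|a_k]\mapsto[a|a_1|\dots|a_k]$ of $B(\bA)$ shows that under (\ref{OI}) the map $\rho$ is induced, up to sign, by the composition of $B(\bI)\arr B(\bM)$ with
\[
\tau:B(\bM)[1]\arr R\otimes B(\q),\qquad x[a_1|\dots|a_k]\mapsto[\tr(x)|a_1|\dots|a_k].
\]
In particular $\rho$ maps $O_{1,1}=H_0(R^\times,R^e)=R$ isomorphically onto $Rs$.

\begin{cor}\label{subalgebra}
The image $\cR$ is an $R$-subalgebra and a right subcomodule of $R\otimes\cT$, and it contains $s$.
\end{cor}
\begin{proof}
Apply $-\otimes^L_{\bA\otimes\bA}\q$ to Proposition \ref{pairing}, and then pass to $-\otimes^L_\bA\q$ in the last term. This gives a map $O\otimes_RO\arr O$. The projections of the four modules onto their common part $R$ of rank zero commute with $f$, $g$ and $h$. So $\rho$ carries this map to the one induced by the multiplication $\bA\otimes\bA\arr\bA$, which is the product of $R\otimes\cT$. The other claims were noted above.
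\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Goncharov Lie coalgebra of a local ring}\label{sec-gon}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we show that the subalgebra $\cR$ is large.

\begin{lem}\label{euler}
The map $H_\ast(B(\bM)[1])\arr R\otimes Q\cT$ induced by $\tau$ is surjective.
\end{lem}
\begin{proof}
Let $\lambda:\bA\arr\bM$ take a chain of rank $n$ to the same chain with coefficient the identity matrix $I_n$. This is a chain map. It is a derivation, because $I_{a+b}=(I_a\oplus0)+(0\oplus I_b)$. So applying $\lambda$ to one letter at a time defines a chain map $B(\q)\arr B'(\bM)$. Applying the trace to the letter from $\bM$ defines a chain map $B'(\bM)\arr R\otimes B(\q)$. In rank $n$ their composition is multiplication by $n$. Hence the second map is surjective on homology in positive rank. It is linear over $B(\q)$ and restricts to $\tau$ on $B(\bM)[1]$. By (\ref{shuffle}), the image of $\tau$ therefore generates the augmentation ideal of $R\otimes\cT$.
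\end{proof}

We have to pass from $\bM$ to $\bI$. For a subgroup $Z\subseteq R^\times$ put $\Theta_Z=C_\ast(Z,R^e)$, where $u\in Z$ acts by $u\otimes u^{-1}$. It is a subcomplex of $\bI_1$, and the trace maps it to $R$. Let $Y_Z$ be the cone of
\[
C_\ast(Z,R)=\Theta_Z\otimes_{R^e}R\larr R\otimes^L_{R^e}R.
\]
On $H_0$ this map is the identity of $R$. On $H_1$ it is, up to sign, the map $\dlog:R\otimes Z\arr\Omega_R^1$. If $H$ is a symmetric bimodule, then
\begin{equation}\label{cone}
{\rm cone}\big(\Theta_Z\otimes_{R^e}H\arr R\otimes^L_{R^e}H\big)\simeq Y_Z\otimes^L_RH.
\end{equation}

\begin{lem}\label{generate}
Let $n\geq1$ and suppose that in rank $n$ the group $O$ vanishes in excess less than $e-1$. Then in rank $n$:
\par{\rm(i)} the part of $O$ of excess $e-1$ is isomorphic to the part of $Q\cT(R[\epsilon])$ of order $1$ and excess $e$;
\par{\rm(ii)} if $Q\cT$ vanishes in excess $e-1$, then $\cR\arr R\otimes Q\cT$ is surjective in excess $e$.
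\end{lem}
\begin{proof}
Let $G=\GL_n(R)$. By Shapiro's lemma and the K\"unneth formula, $B(\bI)_n$ is quasi-isomorphic to $C_\ast(G,\cK)$, where
\[
\cK_k=\bigoplus_{R^n=V_0\oplus\dots\oplus V_k}V_0\otimes V_0^\ast.
\]
Here all $V_i$ are nonzero and the differential merges adjacent summands. In the same way $B(\bM)_n$ is computed by $R\otimes_{R^e}\cK$, and $B(\q)_n$ by the complex of ordered decompositions of $R^n$ with trivial coefficients. The map $\tau$ comes from a map of these complexes.

A central element $u\in R^\times$ of $G$ acts on $\cK$ by $u\otimes u^{-1}$. It acts trivially on $H_\ast(G,\cK)$, and the units span $R$. So the homology of $B(\bI)_n$ consists of symmetric bimodules. By hypothesis it vanishes below the degree $d=2n+e-2$. Since $B(\bM)=R\otimes^L_{R^e}B(\bI)$, we get $H_d(B(\bI))_n\simeq H_d(B(\bM))_n$. Together with Lemma \ref{dual} this proves (i).

The centre acts trivially on the complexes for $B(\bM)$ and $B(\q)$. So the Pontryagin product with $u\in R^\times$ defines operators $\mu_u$ of degree one on $H_\ast(B(\bM))$ and on $\cT$, which commute with $\tau$ up to sign. On $\cT$ the operator $\mu_u$ is a derivation, because $uI_{a+b}=(uI_a\oplus I_b)(I_a\oplus uI_b)$.

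Take $Z=R^\times$. The map $\dlog$ is surjective, so $Y_Z$ has no homology below degree $2$. By (\ref{cone}) the map
\[
C_\ast(R^\times\times G,\cK)\simeq\Theta_Z\otimes_{R^e}C_\ast(G,\cK)\larr C_\ast(G,R\otimes_{R^e}\cK)
\]
is then surjective on $H_{d+1}$. Compose it with the automorphism $(u,g)\mapsto(u,u^{-1}g)$ of $R^\times\times G$. The first factor now acts trivially on $\cK$, and the map becomes the Pontryagin product. By the K\"unneth formula, $H_{d+1}(B(\bM))_n$ is spanned by the image of $H_{d+1}(B(\bI))_n$ and by the classes $\mu_u(x)$ with $x\in H_d(B(\bM))_n$.

For such an $x$ the class $\tau(x)$ has excess $e-1$. Under the hypothesis of (ii) it is decomposable, and so is $\tau(\mu_ux)=\pm\mu_u\tau(x)$. Now (ii) follows from Lemma \ref{euler}.
\end{proof}

For fields the next theorem is proved in \cite{gkrw}, by classifying the invariant bilinear forms on Steinberg modules. Our argument is different.

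\begin{thm}\label{vanishing}
Let $R$ be a local $\q$-algebra. Then $X_{n,d}(R)=0$ for $n\geq2$ and $d\leq2n-2$. Moreover $O(R)$ vanishes in excess less than $-1$.
\end{thm}
\begin{proof}
Apply Lemma \ref{generate}(i) to the lowest nonzero group in each rank. By Theorem \ref{gkrw} for $R[\epsilon]$, the group $O$ vanishes in excess less than $-2$. Let $W(R)$ be the part of $Q\cT$ of excess $-1$, summed over all ranks. By Theorem \ref{gkrw} and Lemma \ref{generate}(ii), every element of $W(R)$ lifts to an element of $\cR$ of excess $-1$.

Suppose that $W(R)$ contains $k$ linearly independent elements. Since $\cT$ is a free graded commutative algebra, the product of their lifts is nonzero. It has excess $-k$, and by Corollary \ref{subalgebra} it lies in $\cR$. Hence $k\leq2$. So $\dim_\q W(R)\leq2$ for every local $\q$-algebra $R$.

We use this for $R'=R[\epsilon_1,\epsilon_2]/(\epsilon_1^2,\epsilon_2^2)$. In order $(0,0)$ the space $W(R')$ contains $s$. By Lemma \ref{generate}(i), in each of the orders $(1,0)$ and $(0,1)$ it contains a copy of the part of $O(R)$ of excess $-2$. That part must therefore be zero. The argument of the previous paragraph now gives $k\leq1$, so $W(R)=\q s$.
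\end{proof}

The element $s$ is primitive, and by Theorem \ref{vanishing} the Hopf algebra $\cT/(s)$ lives in excess at least $0$. Let $\cH=\cH(R)$ be its quotient by the elements of positive excess, and let $\pi:\cT\arr\cH$ be the projection. Then $\cH$ is a commutative Hopf algebra graded by the weight. Its space of indecomposables is the Lie coalgebra
\[
\cG(R):=\bigoplus_{n\geq1}\cG_n(R),\qquad\cG_n(R)=X_{n,2n-1}(R).
\]
For a field this is the Goncharov Lie coalgebra of \cite{krs1}. We have $\cH_1=\cG_1=R^\times\otimes_{\mathbb Z}\q$.

Let $T\cG_n(R)=\cG_n(R[\epsilon])_1$. By Lemma \ref{generate}(i) it is isomorphic to $O_{n,2n-1}$. The part of $\cT$ of excess $-1$ is $s\cH$. So we can define the \emph{symbol}
\[
\chi:T\cG_n(R)\larr R\otimes\cH_{n-1}\qquad\text{by}\qquad\rho(x)=s\,\chi(x).
\]
It is a map of right $\cH$-comodules, and an isomorphism for $n=1$. By Lemma \ref{dual} it is compatible with the cobracket of $\cG(R[\epsilon])$. Let $\cE\subseteq R\otimes\cH$ be its image.

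\begin{prp}\label{symbol}
The image $\cE$ is an $R$-subalgebra and a right subcomodule of $R\otimes\cH$. Its part of weight one is the kernel of $\dlog:R\otimes\cH_1\arr\Omega^1_R$. The algebra $R\otimes\cH$ is generated by $\cE$ and $\cH_1$.
\end{prp}
\begin{proof}
We claim that $\cE=\pi(\cR)$. If $y\in\cR$ has excess $0$, then $sy\in\cR$ by Corollary \ref{subalgebra}, so $\pi(y)\in\cE$. Conversely let $y\in R\otimes\cT$ have excess $0$ and let $sy\in\cR$. Apply the coproduct to $sy$ and take the coefficient of $s$ in the second factor. Since $\cR$ is a subcomodule, the result lies in $\cR$. It is congruent to $y$ modulo $s$. Hence $\pi(y)\in\pi(\cR)$.

The first statement now follows from Corollary \ref{subalgebra}. The last one follows from Theorem \ref{vanishing} and Lemma \ref{generate}(ii) with $e=0$ and $n\geq2$.

Finally $\cE_1$ is the image of $H_1(R^\times,R^e)\arr H_1(R^\times,R)$. The kernel $\mathfrak i$ of $R^e\arr R$ is generated by the elements $u\otimes u^{-1}-1$, so $H_0(R^\times,\mathfrak i)=\mathfrak i/\mathfrak i^2=\Omega^1_R$. The connecting map $H_1(R^\times,R)\arr H_0(R^\times,\mathfrak i)$ is $\pm\dlog$, and this proves the second statement.
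\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Functional equations and polynomial rings}\label{sec-poly}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For a graded $F$-algebra $A$ put $\cG(A)=\bigoplus_{w\geq0}\cG(A)_w$, with the convention of Section \ref{sec-alg}. The part of order zero is $\cG(F)$. We use the superscript $+$ for the sum of the parts of positive order.

Let $P$ be a graded polynomial ring over $F$. We define subspaces $J_n(P)\subseteq\cG_n(P)^+$ by induction on $n$. Put $J_1(P)=0$, and for $n\geq2$ put
\[
J_n(P):=\ker\Big(\cG_n(P)^+\overset{\delta}{\larr}\Lambda^2\big(\textstyle\bigoplus_{k<n}\cG_k(P)/J_k(P)\big)\Big).
\]
These spaces are functorial in $P$. For any graded $F$-algebra $A$, let $J(A)$ be the image of $J(P)$ under a surjection $P\arr A$. Every map from a polynomial ring to $A$ lifts to $P$, so this is independent of the choice. We define
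\[
\cL(A):=\cG(A)/J(A).
\]
It is a Lie coalgebra, functorial in $A$, with $\cL(A)_0=\cG(F)$ and $\cL_1(A)=\cG_1(A)$. This is Goncharov's inductive definition of functional equations \cite{gon1995}, with formal families in place of rational ones.

The logarithm identifies $\cL_1(P)^+$ with $P_+$, and on this subspace $\dlog$ becomes the differential $d$. So in positive order $\dlog$ maps $\Lambda^n\cL_1(P)$ to exact forms.

\begin{thm}\label{smooth}
Let $P$ be a graded polynomial ring over $F$. For $n\geq1$ the sequence
\[
0\arr\cL_n(P)\arr(\Lambda^2\cL(P))_n\arr\cdots\arr\Lambda^n\cL_1(P)\overset{\dlog}{\larr}d\Omega_P^{n-1}\arr0
\]
is exact in every order $w>0$.
\end{thm}
\begin{proof}
The sequence splits according to the multidegree in the variables of $P$. By (O) the summands do not depend on the degrees assigned to the variables, so we may take these to be $1$. By Lemma \ref{polar} it is then enough to treat the order $(1,\dots,1)$ for the ring $R[\epsilon]$, where
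\[
R=F[\epsilon_1,\dots,\epsilon_{w-1}]/(\epsilon_1^2,\dots,\epsilon_{w-1}^2),\qquad\epsilon=\epsilon_w.
\]
Call an order \emph{square free} if all its entries are $0$ or $1$. Only square free orders will matter. In these orders $J(R[\epsilon])$ agrees with $J(P)$, so it is given by the same inductive rule.

Let $\bar\cH$ be the quotient Hopf algebra of $\cH(R)$ whose Lie coalgebra is $\cL=\cL(R)$. Let $\bar\cE\subseteq R\otimes\bar\cH$ be the image of $\cE$, and let $\bar\chi:T\cG_n(R)\arr\bar\cE_{n-1}$ be the induced map. We claim that in square free orders
\[
\ker\bar\chi=J_n(R[\epsilon])\cap T\cG_n(R).
\]
For $n=1$ both sides vanish. Let $n\geq2$. By induction, $x\in T\cG_n(R)$ lies in $J_n$ if and only if the coaction takes $\bar\chi(x)$ to zero in $R\otimes\bar\cH\otimes\cL$. In characteristic zero an element of $\bar\cH$ with this property is a constant. Since $\bar\chi(x)$ has positive weight, the claim follows. Thus the part of our complex which is linear in $\epsilon$ is the part of weight $n-1$ of the Chevalley-Eilenberg complex
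\begin{equation}\label{ce}
\bar\cE\larr\bar\cE\otimes\cL\larr\bar\cE\otimes\Lambda^2\cL\larr\cdots.
\end{equation}

We compute its cohomology by resolving $\bar\cE$. Let
\[
\theta:R\otimes\bar\cH\larr R\otimes\cH_1\otimes\bar\cH\overset{\dlog\otimes1}{\larr}\Omega^1_R\otimes\bar\cH,
\]
where the first map is a component of the coproduct. This is an $R$-linear derivation and a map of right comodules. By Proposition \ref{symbol} it vanishes on $\bar\cE$.

Let $Z\subseteq\cH_1$ be the $\q$-span of a transcendence basis of $F$ over $\q$ and of the units $1+\epsilon_i$. The map $\dlog:R\otimes\Lambda^kZ\arr\Omega_R^k$ is surjective, and it is bijective in square free orders. Hence by Proposition \ref{symbol} the multiplication
\[
\bar\cE\otimes\Sym\,Z\larr R\otimes\bar\cH
\]
is surjective. It carries the exterior derivative in the variables $Z$ to $\theta$. So if a polynomial of square free order lies in its kernel, then so do its partial derivatives. By induction on the degree such a polynomial is zero. Therefore the multiplication is bijective in square free orders. By the Poincar\'e lemma the sequence of right comodules
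\begin{equation}\label{resolution}
0\arr\bar\cE\arr R\otimes\bar\cH\overset{\theta}{\larr}\Omega^1_R\otimes\bar\cH\overset{\theta}{\larr}\Omega^2_R\otimes\bar\cH\arr\cdots,
\end{equation}
where $\theta(\omega\otimes x)=\omega\wedge\theta(x)$, is exact in these orders. It preserves weights if we give $\Omega^k_R$ the weight $k$.

The complex $\bar\cH\otimes\Lambda^\bullet\cL$ is a resolution of $\q$. So the double complex $\Omega_R^\bullet\otimes\bar\cH\otimes\Lambda^\bullet\cL$ shows that in weight $n-1$ the complex (\ref{ce}) has cohomology only in degree $n-1$, that is, at its last term $R\otimes\Lambda^{n-1}\cL_1$. The quotient of that term by the image of $\bar\cE_1\otimes\Lambda^{n-2}\cL_1$ is $\Omega^{n-1}_R$, by Proposition \ref{symbol}. The cobracket of $\cL_2$ imposes no further relation, because $\theta^2=0$ on $\bar\cH_2$. So $\dlog$ identifies the last cohomology group with $\Omega_R^{n-1}$.

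Finally, in square free orders $\omega\mapsto d(\epsilon\omega)$ is an isomorphism from $\Omega^{n-1}_R$ onto the part of $d\Omega_P^{n-1}$ which is linear in $\epsilon$. It carries $a\,\dlog(u_2\wedge\dots\wedge u_n)$ to $\dlog((1+\epsilon a)\wedge u_2\wedge\dots\wedge u_n)$. This completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Bloch-Wigner exact sequence in weight $n$}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By a graded Artinian complete intersection over $F$ we mean an algebra
\[
A=F[x_1,\dots,x_r]/(f_1,\dots,f_r),
\]
where the $x_i$ have positive degrees and $f_1,\dots,f_r$ is a regular sequence of homogeneous polynomials. Goodwillie's theorem identifies the relative $K$-theory of a nilpotent ideal in a $\q$-algebra with relative cyclic homology \cite{goodwillie}. This identification respects the eigenspaces of the Adams operations \cite{cat1991}, \cite{chw}. In our case it reads
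\begin{equation}\label{goodw}
K_{j}^{(n)}(A,A_+)\simeq HC_{j-1}^{(n-1)}(A)^+.
\end{equation}

\begin{thm}\label{main}
Let $F$ be a field of characteristic zero and let $A=F\oplus A_+$ be a graded Artinian complete intersection over $F$. Then for all $n\geq 1$ and all $i$,
\[
H^i(\Lambda^\bullet\cL(A))_n^+\simeq K_{2n-i}^{(n)}(A,A_+).
\]
In particular we have the exact sequence
\[
0 \arr K_{2n-1}^{(n)}(A,A_+) \arr \cL_n(A)^+ \overset{\delta}{\larr} (\Lambda^2\cL(A))_n^+.
\]
\end{thm}
\begin{proof}
Let $P_\bullet\arr A$ be a simplicial resolution by graded polynomial rings over $F$. For example, we can take the bar construction computing $F[x]\otimes^L_{F[y]}F$, where $y_i\mapsto f_i$.

We first show that $\pi_0\cL(P_\bullet)=\cL(A)$. Fix an order $w$, and replace all rings by their quotients by the elements of degree greater than $w$. The kernel of the surjection $\GL_n(P_\bullet)\arr\GL_n(A)$ then has a finite filtration whose quotients are contractible simplicial abelian groups. So the total complex of $\bA(P_\bullet)$ is quasi-isomorphic to $\bA(A)$. By the Eilenberg-Zilber theorem the same holds for the tensor powers, and hence for the Harrison complexes. We obtain a spectral sequence
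\[
\pi_jX_{n,d}(P_\bullet)_w\Rightarrow X_{n,d+j}(A)_w.
\]
For $w>0$ its terms with $d<2n-1$ vanish, by Theorem \ref{vanishing}. For $w=0$ the simplicial objects are constant. Thus $\pi_0\cG(P_\bullet)=\cG(A)$, and dividing by the image of $J(P_0)$ gives our claim.

Now fix $n$ and consider the double complex with terms $(\Lambda^i\cL(P_j))_n^+$, where $1\leq i\leq n$ and $j\geq0$. Let $D$ be its total complex, with this term in degree $i-j$. By Theorem \ref{smooth},
\[
H^i(D)\simeq\pi_{n-i}(d\Omega_{P_\bullet}^{n-1})^+.
\]
For a polynomial ring $P$ the de Rham complex is acyclic in positive order. So $HC_\ast^{(n-1)}(P)^+$ is concentrated in degree $n-1$, where it is
\[
(\Omega^{n-1}_P/d\Omega_P^{n-2})^+\simeq(d\Omega_P^{n-1})^+;
\]
see \cite[\S\S3.4, 4.6]{loday}. Cyclic homology and its eigenspaces can be computed from $P_\bullet$. Therefore (\ref{goodw}) gives
\begin{equation}\label{hyper}
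H^i(D)\simeq HC^{(n-1)}_{2n-i-1}(A)^+\simeq K_{2n-i}^{(n)}(A,A_+).
\end{equation}

These groups vanish for $i\leq0$. Indeed, the cotangent complex of $A$ over $\q$ is a complex of free modules in degrees $0$ and $1$. Its $(n-1)$-st derived exterior power is $\Omega_{P_\bullet}^{n-1}$, so $\pi_j\Omega^{n-1}_{P_\bullet}=0$ for $j\geq n$. In order $w>0$ the surjection $d:\Omega_{P_\bullet}^{n-1}\arr d\Omega_{P_\bullet}^{n-1}$ has a simplicial section, namely $1/w$ times the contraction with the Euler derivation. Hence $\pi_j(d\Omega_{P_\bullet}^{n-1})^+=0$ for $j\geq n$.

It remains to prove that $\pi_j\cL_n(P_\bullet)=0$ for all $j>0$. We use induction on $n$. The terms of $D$ with $i\geq2$ form a subcomplex $D'$ and involve only the $\cL_k$ with $k<n$. By induction and the K\"unneth formula, $(\Lambda^i\cL(P_\bullet))_n$ is a resolution of $(\Lambda^i\cL(A))_n$ for $i\geq2$. So $D'$ has no cohomology below degree $2$. For $j>0$ both ends of the exact sequence
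\[
H^{1-j}(D)\larr\pi_j\cL_n(P_\bullet)^+\larr H^{2-j}(D')
\]
therefore vanish, and this completes the induction. It follows that $D$ is quasi-isomorphic to $(\Lambda^\bullet\cL(A))^+_n$. Now (\ref{hyper}) proves the theorem.
\end{proof}

\begin{cor}\label{truncated}
Let $A=F[t]/(t^m)$. For $1\leq i\leq n$ we have
\[
H^i(\Lambda^\bullet\cL(A))^+_n\simeq(\Omega_F^{i-1})^{m-1},
\]
with one summand in each order $w$ such that $(n-i)m<w<(n-i+1)m$.
\end{cor}
\begin{proof}
The group $HC_j(\q[t]/(t^m))^+$ vanishes for odd $j$. For $j=2k$ it lies in the eigenspace $HC^{(k)}$, and it is one dimensional in each order $km<w<(k+1)m$ and zero in the other orders \cite[\S5.4]{loday}. In positive order the periodicity operator vanishes. So the K\"unneth formula gives
\[
HC_j(A)^+\simeq\bigoplus_k\Omega_F^{j-2k}\otimes HC_{2k}(\q[t]/(t^m))^+,
\]
where the $k$-th summand is the eigenspace $HC^{(j-k)}$. Take $j=2n-i-1$ and $k=n-i$, and apply (\ref{goodw}) and Theorem \ref{main}.
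\end{proof}

\begin{exa}
(i) For the dual numbers the cohomology in weight $n$ is $F,\Omega_F^1,\dots,\Omega_F^{n-1}$, as predicted in \cite{gon2004}.

(ii) For $i=1$, Corollary \ref{truncated} identifies the kernel of $\delta$ on $\cL_n(F[t]/(t^m))^+$ with $F^{m-1}$, in the orders $(n-1)m+1,\dots,nm-1$. For $n=2$ these are the degrees of the additive dilogarithms of \cite{unver2009}.

(iii) For $R=F$, the sequence (\ref{resolution}) computes the first order:
\[
\cL_{n+1}(F[\epsilon])_1\simeq\ker\big(F\otimes\cH_n(F)\overset{\theta}{\larr}\Omega^1_F\otimes\cH_{n-1}(F)\big).
\]
For $n=1$ the right hand side is the kernel of $\dlog:F\otimes_{\mathbb Z} F^\times\arr\Omega^1_F$, which is Cathelineau's additive Bloch group \cite{cat1988}.
\end{exa}

\begin{rem}
(i) The complete intersection hypothesis was used only for the vanishing of (\ref{hyper}) in degrees $i\leq0$. The isomorphism (\ref{hyper}) itself holds for every graded Artinian $F$-algebra.

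(ii) We expect that $J(P)=0$, so that $\cL(A)=\cG(A)$, but we have not proved this. In Theorem \ref{smooth} the injectivity of the first map, for $n\geq2$, is part of the definition of $\cL$, as it is in Cathelineau's complexes \cite{cat1996}. What is proved there is the exactness at all the other places.

(iii) Our theorem concerns the complex of the whole Lie coalgebra. We make no claim about the smaller complexes built from classical polylogarithms, or about the part of order zero, which is Goncharov's conjecture for $F$ itself.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The rank spectral sequence}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

There is a second way to generalize the Bloch-Wigner sequence, in which no quotient is taken. For a local $\q$-algebra $R$ we have algebra maps $\q[\sigma]\arr\bA\arr\q[\sigma]$. Using the relative cotangent complex, put
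\[
\Phi:=L_{\bA/\q[\sigma]}\otimes^L_\bA\q[\sigma].
\]
Its parts of rank $r$ form a sequence
\[
0=\Phi_0\overset{\sigma}{\larr}\Phi_1\overset{\sigma}{\larr}\Phi_2\overset{\sigma}{\larr}\cdots.
\]
The cone of $\Phi_{r-1}\arr\Phi_r$ has homology $X_{r,\ast}(R)$, with the class of $\sigma$ omitted. The homology of $\bA/(\sigma-1)$ is $H_\ast(\GL(R))$, which is freely generated by the rational $K$-groups of positive degree. So these $K$-groups are the homology of the colimit. We obtain a spectral sequence
\[
E^1_{r,d}=X_{r,d}(R)\Rightarrow K_d(R)\otimes_{\mathbb Z}\q,\qquad d^1:X_{r,d}\arr X_{r-1,d-1}\qquad(d>0).
\]
We take this as the definition of the rational rank spectral sequence; compare \cite{rognes}, \cite{gkrw}, \cite{krs1}. Rognes conjectured that for a field it collapses at $E^2$; see the introduction of \cite{krs1}. We prove the formal analogue.

\begin{thm}\label{rognes}
Let $P$ be a graded polynomial ring over $F$, let $0<w\leq N$, and let $A=P/P_{>N}$. In order $w$ the rank spectral sequence of $A$ has $E^2_{r,\ast}=0$ for all $r\geq2$. Hence for every $n\geq1$ the sequence
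\[
0\arr\cG_n(A)\arr X_{n-1,2n-2}(A)\arr\cdots\arr X_{2,n+1}(A)\arr\Lambda^n\cG_1(A)\arr K_n(A)\arr0
\]
is exact in order $w$.
\end{thm}
\begin{proof}
The second claim follows from the first and Theorem \ref{vanishing}. For the first, Lemma \ref{polar} reduces us to the order $(1,\dots,1)$ for the ring $R[\epsilon]$ from the proof of Theorem \ref{smooth}. By Lemma \ref{dual}, the part of $\Phi(R[\epsilon])$ which is linear in $\epsilon$ is computed by $\bM[1]\otimes^L_\bA\q[\sigma]$.

Let $\bD=\bC\otimes^L_\bA\q[\sigma]$, so that $\bD_0=R$. We have a triangle of complexes of bimodules
\begin{equation}\label{triangle}
\bI\otimes^L_\bA\q[\sigma]\larr R[\sigma]\larr\bD,
\end{equation}
compatible with $\sigma$. We claim that in square free orders the map
\begin{equation}\label{zero}
\sigma:HH_\ast(R,\bD_r)\larr HH_\ast(R,\bD_{r+1})
\end{equation}
is zero for every $r\geq0$.

Apply $-\otimes^L_{\bA\otimes\bA}(\q[\sigma]\otimes\q[\sigma])$ to Proposition \ref{pairing}. This shows that in the derived category of bimodules $\sigma:\bD_r\arr\bD_{r+1}$ factors as
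\[
\bD_0\otimes_R\bD_r\overset{\sigma\otimes1}{\larr}\bD_1\otimes_R\bD_r\larr\bD_{r+1}.
\]
Let $Z\subseteq R^\times$ be the subgroup generated by a transcendence basis of $F$ and the groups $1+\q\epsilon_i$. In rank one, (\ref{triangle}) shows that the composition $\Theta_Z\arr R\overset{\sigma}{\arr}\bD_1$ is zero. Therefore (\ref{zero}) vanishes on the image of $HH_\ast(R,\Theta_Z\otimes_R\bD_r)$.

By the Hochschild-Kostant-Rosenberg theorem for $F$ and the K\"unneth formula, the complex $Y_Z$ of Section \ref{sec-gon} is acyclic in square free orders. The homology groups of $\bI$ and of $R\otimes\bA$ are symmetric bimodules, so those of $\bD_r$ have finite filtrations with symmetric quotients. All their orders are nonnegative. By (\ref{cone}) the map
\[
HH_\ast(R,\Theta_Z\otimes_R\bD_r)\larr HH_\ast(R,\bD_r)
\]
is then bijective in square free orders. This proves the claim.

From now on we restrict to these orders. Let $N_r$ be the homology of the rank $r$ part of $\bM\otimes^L_\bA\q[\sigma]$. Applying $R\otimes^L_{R^e}-$ to (\ref{triangle}) gives exact sequences
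\[
HH_{\ast+1}(R,\bD_r)\larr N_r\overset{p}{\larr}HH_\ast(R)\overset{\sigma^r}{\larr}HH_\ast(R,\bD_r),
\]
where $p\sigma=p$. By the claim, $p$ is surjective for $r\geq1$ and $\ker p=\ker\sigma$.

Let $N_r\overset{q}{\arr}E_r^1\overset{\partial}{\arr}N_{r-1}$ be the other two maps of the exact couple, so that $d^1=q\partial$. Take $r\geq2$ and $x\in E^1_r$ with $d^1x=0$. Then $\partial x=\sigma y$ for some $y$, and $\sigma^2y=0$. So $p(y)=0$, and hence $\partial x=0$. Write $x=q(x')$. Since $p$ is surjective on $N_{r-1}$, we can change $x'$ by an element of $\sigma N_{r-1}$ so that $p(x')=0$. Then $\sigma x'=0$, so $x'=\partial x''$ and $x=d^1x''$. Thus $E^2_r=0$.
\end{proof}

\end{document}
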